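\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sm}{\setminus}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\varepsilon}
\newcommand{\G}{\mathsf{G}}
\newcommand{\M}{\mathsf{M}}

\begin{document}

\title[Generic regularity of branch points]{Generic regularity of branch points for minimizers of the two-phase Bernoulli functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
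In \cite{DSV} it was shown that the two free boundaries of a minimizer of the Alt--Caffarelli--Friedman functional are $C^{1,\eta}$ hypersurfaces near the points where they meet. This paper describes how they come apart. We prove, in every dimension $n\ge3$ and for generic boundary data, that the branch points form a $C^{1,\gamma}$ manifold of dimension $n-2$, that the two-phase free boundary is a hypersurface bounded by this manifold, and that the phases separate to order exactly $3/2$ at every branch point. This is the analogue of Schaeffer's conjecture for two-phase free boundaries.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{ACF}, Alt, Caffarelli and Friedman began the study of two-phase functionals such as
\begin{equation}\label{J}
J(u)=\int_\Omega|\nabla u|^2+q_+^2\chi_{\{u>0\}}+q_-^2\chi_{\{u<0\}},\qquad q_\pm>0 .
\end{equation}
They showed that minimizers are Lipschitz, and this remains true for almost-minimizers \cite{DT}, even with variable coefficients \cite{DEST1}. The geometry of the free boundaries $\Gamma^\pm=\Omega\cap\p\{\pm u>0\}$ is less well understood. A point of $\Gamma^+\cap\Gamma^-$ is called a \emph{two-phase point}. It is a \emph{branch point} if it is a limit of points that lie on only one of $\Gamma^\pm$, so that a layer of the zero phase opens there.

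De Philippis, Spolaor and Velichkov \cite{DSV}, after the planar result of \cite{SV}, proved that $\Gamma^+$ and $\Gamma^-$ are $C^{1,\eta}$ hypersurfaces near every two-phase point. This gives no information on the set where they touch. David, Engelstein, Smit Vega Garcia and Toro \cite{DEST2} showed that minimizers do have branch points, and that for almost-minimizers the branch set can have very little structure. Ferreri, Spolaor and Velichkov proved that the branch set of a minimizer is locally finite when $n=2$ \cite{FSV2}, and that it has dimension at most $n-2$ when the phases are separated by an analytic hypersurface \cite{FSV1}.

The linearization at a branch point contains the Signorini problem, whose free boundary need not be a manifold. It is thus natural to ask, as Schaeffer \cite{Sc} did for the obstacle problem, whether the simplest picture is the generic one. Our main result says that it is, with no upper bound on the dimension.

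\begin{theorem}\label{T:main}
Let $n\ge3$, let $\Omega\subset\R^n$ be a bounded smooth domain, let $q_\pm$ be positive constants, and let $1\le l\le\infty$. There are $\gamma>0$ and a dense $G_\delta$ set $\mathcal G\subset C^l(\p\Omega)$ such that, for $g\in\mathcal G$, the minimizer $u$ of $J$ with boundary data $g$ is unique and has the following properties.
\begin{enumerate}[(i)]
\item The branch points form a (possibly empty) $C^{1,\gamma}$ manifold $\mathcal B$ of dimension $n-2$, and $\Gamma^+\cap\Gamma^-$ is a $C^{1,\gamma}$ hypersurface with boundary $\mathcal B$.
\item For each $x\in\mathcal B$ there are a vector $b\ne0$, tangent to $\Gamma^+$ and normal to $\mathcal B$, and a constant $C$, such that for small $r$
\begin{equation}\label{sep}
\int_{\Gamma^+\cap B(x,r)}\Big|\dist(\xi,\Gamma^-)-\big(b\cdot(\xi-x)\big)_+^{3/2}\Big|^2d\mathcal H^{n-1}(\xi)\le Cr^{n+2+2\gamma}.
\end{equation}
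\item $|\nabla u^\pm|>q_\pm$ on $(\Gamma^+\cap\Gamma^-)\sm\mathcal B$.
\end{enumerate}
Moreover, let $t_\alpha$, $\alpha\in\mathbb N^n$, be independent and uniformly distributed in $[-1,1]$. Then for every $g\in C^l(\p\Omega)$ and $\ep>0$,
\begin{equation}\label{random}
g+\ep\sum_\alpha t_\alpha\frac{x^\alpha}{\alpha!}\in\mathcal G\quad\text{almost surely.}
\end{equation}
\end{theorem}

One-phase free boundaries of minimizers are smooth when $n\le4$ \cite{JS}, and also when $n=5,6$ by the preprint \cite{O}. In these dimensions Theorem \ref{T:main} therefore describes a generic free boundary at all of its points.

Generic regularity has been studied for several other free boundary problems, always in low dimensions. For the obstacle problem it is due to Monneau \cite{M} when $n=2$, to Figalli, Ros-Oton and Serra \cite{FRS} when $n\le4$, and to Kim \cite{K} when $n=5$. For the Signorini problem, \cite{FR} and \cite{FT} reach $n\le4$. For the one-phase Bernoulli problem, see \cite{FY}. The method of \cite{M,FRS,FT,FY} is to follow a monotone family of solutions and to compare the speed at which singular points disappear with the dimension of the set where they can occur. This comparison fails in high dimensions. It is also poorly suited to branch points, since raising the data moves $\Gamma^+$ and $\Gamma^-$ in the same direction.

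Our argument differs from these in two ways. First, we use perturbations that have many parameters and no sign. Call a branch point degenerate if its order is not $3/2$. At a degenerate point of finite order, the gap between the free boundaries has $n$ independent linearized modes that vanish more slowly than the gap itself, while the point has only $n-1$ directions in which to slide. A three-ball inequality for the difference of two solutions turns this count into a Sard-type statement. We need neither a classification of the blow-ups nor their uniqueness. Second, we must produce these modes from $\p\Omega$, although $J$ is not convex and the free boundary may be singular elsewhere. We do so by transporting interior sources to $\p\Omega$ through the two phases, and we control the rest of $\Omega$ by comparison alone.

Several tools are borrowed. The use of a hodograph transform and a frequency function at branch points comes from \cite{FSV1}. Subtracting a model solution with a curved free boundary is an idea of \cite{FRS}, developed in \cite{FZ}, and our treatment of points of infinite order is a variant of the cleaning argument of \cite{FRS}. The three-ball argument goes back to Simon \cite{Si}, and the duality proof of Runge approximation to Lax \cite{L} and Malgrange. Section \ref{S:regular} follows the scheme of \cite{GPS}.

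\begin{remark}
Theorem \ref{T:main} concerns minimizers with constant coefficients, and it does not address one-phase singularities. The assumption $n\ge3$ ensures that functions of finite energy decay at infinity; in the plane the branch set is discrete for all data \cite{FSV2}. The branch points that remain in Theorem \ref{T:main} cannot be removed by a further small perturbation; see Remark \ref{R:persist}.
\end{remark}

The paper is organized as follows. Section \ref{S:prelim} contains the known results that we use and the change of coordinates. In Section \ref{S:freq} we prove the almost monotonicity of a frequency and define degenerate points and their order. In Section \ref{S:regular} we describe the free boundary near nondegenerate points. Section \ref{S:diff} contains the lower bounds for the difference of two solutions, and Section \ref{S:runge} shows how to choose boundary data to which these bounds apply. We prove Theorem \ref{T:main} in Section \ref{S:generic}.

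\section{Preliminaries}\label{S:prelim}

We fix $n$, $\Omega$, $q_\pm$ and $l$ as in Theorem \ref{T:main} and set $X=C^l(\p\Omega)$. A minimizer with data $g\in X$ minimizes $J$ among the functions of $H^1(\Omega)$ with trace $g$. We use the following standard facts (see \cite{ACF,DSV}, and \cite[Chapter 7]{G} for the boundary). Minimizers exist, are locally Lipschitz in $\Omega$, are continuous on $\ol\Omega$, and are harmonic where they do not vanish. If $g_j\to g$ in $X$, any corresponding minimizers have a subsequence that converges uniformly to a minimizer with data $g$.

\medskip
\noindent{\bf Notation:} We write $y=(y',y_n)$, $B_r=B(0,r)$, $B_r^+=B_r\cap\{y_n\ge0\}$ and $B_r'=B_r\cap\{y_n=0\}$. The half-ball contains its flat side, so test functions need not vanish on $B_r'$; the same applies to $\R^n_+$. We set $\|z\|_r^2=r^{-n}\int_{B_r^+}|z|^2$ and $2^*=2n/(n-2)$. Distances between boundary data are measured in the supremum norm.

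\begin{lemma}\label{L:comp}
If $u$ and $u'$ are minimizers, no component of $\{u>u'\}$ is relatively compact in $\Omega$. In particular, $u\le u'$ in $\Omega$ if $u<u'$ on $\p\Omega$.
\end{lemma}

\begin{proof}
Suppose that $O$ is such a component, and exchange $u$ and $u'$ on $O$. This preserves the traces and the sum of the energies. Hence the function $u''$ which equals $u$ on $O$ and $u'$ elsewhere is a minimizer. It agrees with $u'$ near $\p\Omega$.

By the maximum principle, each component of $\{u'>0\}$ contains points arbitrarily close to $\p\Omega$. Let $U$ be the component of $\{u'>0\}\cap\{u''>0\}$ through such a point. Then $u'=u''$ on $U$ by analyticity. Both functions therefore vanish on $\Omega\cap\p U$, so $U$ is the whole component of $\{u'>0\}$. The same argument applies to $\{u'<0\}$ and to $\{\pm u''>0\}$. Thus $u'=u''$, a contradiction.
\end{proof}

Set $H(x)=q_+x_n^+-q_-x_n^-$. We rely on the following regularity theorem.

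\begin{theorem}[\cite{DSV,DS}]\label{T:DSV}
There is $\eta\in(0,1/4)$ with the following properties.
\begin{enumerate}[(a)]
\item Near a two-phase point of a minimizer, $\Gamma^\pm$ are $C^{1,\eta}$ hypersurfaces and $u^\pm$ is $C^{1,\eta}$ up to $\Gamma^\pm$. Moreover
\begin{equation}\label{fbc}
\begin{aligned}
&|\nabla u^+|^2-q_+^2=|\nabla u^-|^2-q_-^2\ge0&&\text{on }\Gamma^+\cap\Gamma^-,\\
&|\nabla u^\pm|=q_\pm&&\text{on }\Gamma^\pm\sm\Gamma^\mp .
\end{aligned}
\end{equation}
\item For each $\ep>0$ there is $\ep_0>0$ such that, if $u$ is a minimizer in $B_{20}$ and $|u-H|\le\ep_0$, then in $B_{10}$ the sets $\Gamma^\pm$ are graphs over $\{x_n=0\}$ and \eqref{fbc} holds. The graphs, and the functions $u-q_\pm x_n$ on $\ol{\{\pm u>0\}}\cap B_{10}$, have $C^{1,\eta}$ norm at most $\ep$.
\item If minimizers $u_j$ converge uniformly to $u$, and two-phase points $x_j$ of $u_j$ converge to $x\in\Omega$, then $x$ is a two-phase point of $u$ and $\nabla u_j^\pm(x_j)\to\nabla u^\pm(x)$.
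\end{enumerate}
\end{theorem}

Parts (b) and (c) record the uniformity of the proof in \cite{DSV}. Iterating the improvement of flatness proved there gives a uniform rate of convergence to the blow-up at all two-phase points. At a one-phase point, this rate controls $u$ down to the distance to the two-phase set, and the one-phase theorem of \cite{DS} applies at smaller scales.

\begin{defn}
A two-phase point $x$ is \emph{critical} if $|\nabla u^\pm(x)|=q_\pm$. We then set $\nu(x)=\nabla u^+(x)/q_+$.
\end{defn}

By \eqref{fbc}, $\Gamma^+=\Gamma^-$ near a two-phase point that is not critical. In particular branch points are critical.

\subsection{Coordinate changes}
Set
\[
F(p)=\frac{|p|^2}{2(1+p_n)},\qquad a=\nabla F,\qquad m_\pm=q_\pm^2(q_+^{-2}+q_-^{-2}).
\]
For a pair $z=(z_+,z_-)$ we define the \emph{gap} and the \emph{mean} by
\[
\G z=z_++z_-,\qquad \M z=\frac{m_+z_+-m_-z_-}{\sqrt{m_+m_-}},
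\]
and we use the scalar product $z\cdot\zeta=\sum_\pm m_\pm z_\pm\zeta_\pm=\G z\,\G\zeta+\M z\,\M\zeta$. Fix $c_0<10^{-2}$ so that $\frac12I\le D^2F(p)\le2I$ for $|p|\le2c_0$.

\begin{defn}\label{D:sol}
A pair $w\in C^1(B_R^+)$ with $|\nabla w|\le c_0$ is a \emph{solution with source} $f=(f_+,f_-)\in L^\infty$ if there is a continuous function $\pi_w$ on $B_R'$, the \emph{pressure}, such that
\begin{gather}
\sum_\pm m_\pm\int a(\nabla w_\pm)\cdot\nabla\zeta_\pm=\int f\cdot\zeta+\int_{B_R'}\pi_w\,\G\zeta\quad\text{for all test pairs }\zeta,\label{sys}\\
\G w\ge0,\qquad\pi_w\ge0,\qquad\pi_w\,\G w=0\qquad\text{on }B_R'.\label{compl}
\end{gather}
The source is zero unless we mention it.
\end{defn}

Let $u$ be as in Theorem \ref{T:DSV}(b). Its \emph{hodograph} is the continuous pair $w$ on $B_9^+$ defined by
\[
u\big(y',\pm(y_n+w_\pm(y))\big)=\pm q_\pm y_n\qquad(y_n>0).
\]
We fix $\ep_0$ so small that $\|w\|_{C^{1,\eta}}\le c_0/2$. The energy of each phase becomes $2q_\pm^2\int(1+F(\nabla w_\pm))\,dy$. Taking first variations, and computing $a_n$, we get
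\begin{equation}\label{hod}
-\dv a(\nabla w_\pm)=\pm\frac{\Delta u}{q_\pm},\qquad -2a_n(\nabla w_\pm)=\frac{|\nabla u|^2}{q_\pm^2}-1,
\end{equation}
where the derivatives of $u$ are evaluated at $(y',\pm(y_n+w_\pm))$. By \eqref{fbc}, $w$ is a solution. On $B_9'$, $\G w$ is the vertical distance between $\Gamma^+$ and $\Gamma^-$, and $\pi_w$ is a constant multiple of $|\nabla u^+|^2-q_+^2$. If we add to $u$ a small smooth function supported away from $\{u=0\}$, the hodograph is a solution with the source given by \eqref{hod}.

Let $x$ be a critical point. We \emph{normalize $u$ at $x$ with radius $\rho$} by replacing $u$ with $\rho^{-1}u(x+\rho O\,\cdot)$, where $O$ is orthogonal and $Oe_n=\nu(x)$. Here $\rho$ must be so small that the new domain contains $\ol B_{20}$ and $\sup_{B_{20}}|u-H|<\ep_0$. The hodograph of the new function is called the \emph{normalized hodograph} at $x$. It satisfies
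\begin{equation}\label{norm}
w(0)=0,\qquad|\nabla w(y)|\le|y|^\eta .
\end{equation}

\subsection{Differences of solutions}
Let $v$ be a solution with source $f$, let $w$ be a solution, and set $z=v-w$. With $A_\pm=\int_0^1D^2F(\nabla w_\pm+t\nabla z_\pm)\,dt$ we have
\begin{equation}\label{lin}
\sum_\pm m_\pm\int A_\pm\nabla z_\pm\cdot\nabla\zeta_\pm=\int f\cdot\zeta+\int_{B_R'}(\pi_v-\pi_w)\,\G\zeta,
\end{equation}
and by \eqref{compl}
\begin{equation}\label{sign}
-(\pi_v-\pi_w)\,\G z=(\pi_v+\pi_w)\,|\G z|\ge0\quad\text{on }B_R'.
\end{equation}
The choices $\zeta=(\xi/m_+,\xi/m_-)$ and $\zeta=(\xi,-\xi)$ give
\begin{align}
\int(\nabla\G z+E)\cdot\nabla\xi&=\int\G f\,\xi+\int_{B_R'}(\pi_v-\pi_w)\,\xi,\label{gap}\\
\int(\nabla\M z+E')\cdot\nabla\xi&=\int\M f\,\xi,\label{mean}
\end{align}
where $|E|+|E'|\le C(|\nabla v|+|\nabla w|)|\nabla z|$. The choice $\zeta=\chi^2z$, with $\chi$ a cutoff function, gives
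\begin{equation}\label{cacc}
\int\chi^2|\nabla z|^2+\int_{B_R'}\chi^2\pi_w|\G z|\le C\int|\nabla\chi|^2|z|^2+C\int\chi^2|f||z| .
\end{equation}
Adding a constant pair $(c,-c)$ to $v$ gives another solution, so in \eqref{cacc} we may subtract any constant from $\M z$.

Set $Z=(z_+,-z_-)$. If $v$ and $w$ are the hodographs of $u$ and $u'$, then $u\le u'$ corresponds to $Z_\pm\ge0$. More precisely, either inequality on an annulus implies the other one on the annulus whose radii are moved inwards by $1/4$ from each side. Also $\int_{B_8^+}|Z|\le C\int_{B_9}|u-u'|$, since both integrals measure the region between the graphs.

\begin{lemma}\label{L:moser}
Let $O\subset B_R^+$ be a relatively open half-ball or half-annulus, let $O'\subset O$ be compact, and let $\sigma\ge\sup_O|f|$.
\begin{enumerate}[(a)]
\item If $Y=\sum_\pm\max(Z_\pm,0)$ or $Y=\sum_\pm\max(-Z_\pm,0)$, then $\sup_{O'}Y\le C\int_OY+C\sigma$.
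\item If both $Z_\pm\ge-\sigma$ in $O$, and both $Z_\pm\ge t>0$ on a ball $B\subset O$, then $Z_\pm\ge ct-2\sigma$ on $O'$.
\end{enumerate}
The constants $C,c>0$ depend only on $n,q_\pm,O,O'$ and $B$.
\end{lemma}

\begin{proof}
Let $\beta$ be Lipschitz and nondecreasing, and take $\zeta=\chi^2(\beta(Z_+),-\beta(Z_-))$ in \eqref{lin}. Then $\G\zeta$ is a nonnegative multiple of $\G z=Z_+-Z_-$ at each point. By \eqref{sign},
\[
\sum_\pm m_\pm\int A_\pm\nabla Z_\pm\cdot\nabla\big(\chi^2\beta(Z_\pm)\big)\le\sum_\pm m_\pm\int\chi^2|f_\pm||\beta(Z_\pm)| .
\]
These are the inequalities used in Moser's iteration, summed over the two components. The Sobolev inequality applies to each component, and (a) follows.

For (b) we may assume $\sigma>0$. Set $\Psi_\pm=\log^+\big(t/(Z_\pm+2\sigma)\big)$. The choice $\beta(Z)=-1/(Z+2\sigma)$ bounds $\nabla\Psi_\pm$ in $L^2_\loc(O)$. Since $\Psi_\pm=0$ on $B$, Poincar\'e's inequality bounds $\Psi_\pm$ in $L^2_\loc(O)$. The functions $\beta(Z)=-\Psi^p/(Z+2\sigma)$, $p\ge1$, are also nondecreasing, so Moser's iteration bounds $\Psi_\pm$ on $O'$.
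\end{proof}

\subsection{The Signorini problem}
A \emph{Signorini solution} is a local minimizer $Q$ of the Dirichlet integral in a half-ball, or in $\R^n_+$, under the constraint $Q\ge0$ on $\{y_n=0\}$. We use these results.
\begin{enumerate}
\item[(S1)] Signorini solutions satisfy local $C^{1,1/2}$ estimates up to $\{y_n=0\}$ \cite{AtC}.
\item[(S2)] A nonzero homogeneous solution of degree $\lambda>1$ has $\lambda=3/2$ or $\lambda\ge2$. If $\lambda=3/2$, it is $c\operatorname{Re}(\tau\cdot y'+iy_n)^{3/2}$ with $c>0$ and $|\tau|=1$ \cite{ACS}.
\item[(S3)] A homogeneous solution of even integer degree is a harmonic polynomial, even in $y_n$ \cite{GP}.
\item[(S4)] The boundary of $\{Q(\cdot,0)=0\}$ in $\R^{n-1}$ has locally finite $\mathcal H^{n-2}$ measure \cite[Theorem 1.1]{FS}. In particular it has zero capacity in $\R^n$.
\item[(S5)] Let $W(\zeta)=\int_{B_1^+}|\nabla\zeta|^2-\frac32\int_{\p B_1\cap\R^n_+}\zeta^2$. If $\zeta\in H^1(B_1^+)$ is homogeneous of degree $3/2$ and nonnegative on $B_1'$, there is $\zeta'$, nonnegative on $B_1'$ and equal to $\zeta$ on $\p B_1$, with $W(\zeta')\le\frac{2n+2}{2n+3}W(\zeta)$ \cite{CSV}.
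\end{enumerate}

\section{Almost monotonicity of the frequency}\label{S:freq}

In this section $w$ is the normalized hodograph at a critical point. We want to measure the gap after removing the common bending of $\Gamma^+$ and $\Gamma^-$.

Let $\varphi$ be a polynomial on $\R^{n-1}$ with $\varphi(0)=0$ and $\nabla\varphi(0)=0$. The \emph{model} $P=P_\varphi$ is the analytic pair, defined near $0$ by the Cauchy--Kovalevskaya theorem, such that
\[
\dv a(\nabla P_\pm)=0,\qquad P_\pm=\pm\varphi\ \text{ and }\ \p_nP_\pm=\sqrt{1+|\nabla\varphi|^2}-1\ \text{ on }\{y_n=0\}.
\]
It is a solution with $\G P=\pi_P=0$ on $\{y_n=0\}$, and $\nabla P(0)=0$. Suppose that $\varphi'-\varphi=h(y',0)+O(|y'|^{d+1})$, where $h$ is a harmonic polynomial, even in $y_n$ and homogeneous of degree $d\ge2$. Then
\begin{equation}\label{models}
P_{\varphi'}-P_\varphi=(h,-h)+O(|y|^{d+1}).
\end{equation}
Indeed, each component of the difference solves an equation $\dv(A\nabla\,\cdot)=0$ with $A$ analytic and $A(0)=I$. Its first nonzero Taylor term is therefore harmonic, and is determined by its Cauchy data.

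\begin{lemma}\label{L:freq}
Let $P$ be a model and $\wt w=w-P$. There is $\lambda=\lambda(P)\in\{3/2\}\cup[2,\infty]$ with the following properties.
\begin{enumerate}[(a)]
\item For each finite $\lambda_0\in[1,\lambda]$ and small $r$, $\|\wt w\|_r+r\|\nabla\wt w\|_r\le Cr^{\lambda_0}$. When $P=0$ this holds for $r\le1$, with $C=C(n,q_\pm,\lambda_0)$.
\item If $\lambda<\infty$, then $\|\wt w\|_r=r^{\lambda+o(1)}$. Every sequence $r_j\to0$ has a subsequence along which $\wt w(r_j\cdot)/\|\wt w\|_{2r_j}$ converges in $H^1_\loc(\R^n_+)$. The limit, which we call a blow-up, is homogeneous of degree $\lambda$. Its gap is a Signorini solution, and its mean is a harmonic polynomial which is even in $y_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\wt w=0$ near $0$ we set $\lambda=\infty$. Otherwise let $S_r=\p B_r\cap\R^n_+$ and
\[
D=\int_{B_r^+}|\nabla\wt w|^2,\quad K=\int_{S_r}|\wt w|^2,\quad I=\int_{S_r}\wt w\cdot\p_r\wt w,\quad B=\int_{S_r}|\p_r\wt w|^2 .
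\]
Then $K'=(n-1)K/r+2I$. We test \eqref{lin} with $\wt w$ on $B_r^+$. Since $\pi_w\G\wt w=0$ and $A_\pm=\mathrm{Id}+O(r^\eta)$,
\begin{equation}\label{outer}
I=D+O(r^\eta)\big(D+\sqrt{KD'}\big).
\end{equation}
In particular $K>0$ for small $r$. Next, set
\[
L(y,p)=\sum_\pm m_\pm\big[F(\nabla P_\pm+p_\pm)-F(\nabla P_\pm)-a(\nabla P_\pm)\cdot p_\pm\big].
\]
By convexity, $\wt w$ minimizes $\int L(y,\nabla\wt w)$ under $C^1$-small compactly supported perturbations that keep the gap nonnegative on $\{y_n=0\}$. Radial deformations of the variable $y$ are admissible, and so
\[
\int_{B_r^+}\big(nL-L_p\cdot\nabla\wt w+y\cdot L_y\big)=r\int_{S_r}\Big(L-\sum_\pm L_{p_\pm}\cdot\frac yr\,\p_r\wt w_\pm\Big).
\]
Here $|L_y|\le C|\nabla\wt w|^2$, while $L$ and $L_p$ agree with $\frac12|p|^2$ and its derivative up to a relative error $O(r^\eta)$. Hence
\begin{equation}\label{inner}
rD'=(n-2)D+2rB+O(r^\eta)(D+rD').
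\end{equation}

Set $N=rD/K$, $\sigma=rD'/D\ge0$ and $I=(1+\vartheta)D$. By \eqref{outer}, $N|\vartheta|\le Cr^\eta(N+\sigma)$. Differentiating $\log N$ gives
\begin{equation}\label{Nid}
r(\log N)'=\sigma-(n-2)-2N(1+\vartheta).
\end{equation}
By \eqref{inner} and the inequality $BK\ge I^2$,
\[
r(\log N)'\ge2N\vartheta(1+\vartheta)-Cr^\eta(1+\sigma)\ge-Cr^\eta(1+N+\sigma).
\]
Where $N'<0$, \eqref{Nid} gives $\sigma\le C(1+N)$. Thus $r(\log N)'\ge-Cr^\eta(1+N)$ for all small $r$, which means that
\begin{equation}\label{mono}
\log\frac{N}{1+N}+Cr^\eta\quad\text{is nondecreasing.}
\end{equation}
Let $\lambda=N(0+)\in[0,\infty]$. If $\lambda=0$, Poincar\'e's inequality gives $\|\wt w\|_{2r}/\|\wt w\|_r\to1$, against \eqref{norm}. So $\lambda>0$.

For finite $\lambda_0\in(0,\lambda]$, \eqref{mono} gives $N\ge\lambda_0-Cr^\eta$, and then \eqref{Nid} gives $\sigma\ge n-2+2\lambda_0-Cr^\eta$. We integrate and use $K=rD/N$ to obtain (a).

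If $\lambda<\infty$, integrating \eqref{Nid} from $r$ to $Rr$ shows that $D(Rr)/D(r)\to R^{n-2+2\lambda}$, and hence $K(Rr)/K(r)\to R^{n-1+2\lambda}$. Thus $\|\wt w\|_r=r^{\lambda+o(1)}$, so that $\lambda\ge1+\eta$, and the rescalings $\wt w_j$ are bounded in $H^1_\loc$. Take a weak limit, with gap $Q$ and mean $h$. Test \eqref{gap} with $\chi^2(\G\wt w_j-Q)$ and \eqref{mean} with $\chi^2(\M\wt w_j-h)$. The boundary term is nonpositive because $Q\ge0$ on $\{y_n=0\}$, and it follows that the convergence is strong. In the limit, $Q$ is a Signorini solution and the even extension of $h$ is harmonic. For the limit pair, \eqref{outer} and \eqref{inner} hold with no errors and $N\equiv\lambda$. So $BK=I^2$, and the pair is homogeneous of degree $\lambda$. By (S2), $\lambda=3/2$ or $\lambda\ge2$.
\end{proof}

\begin{defn}
A critical point is \emph{nondegenerate} if $\lambda(0)=3/2$, and \emph{degenerate} otherwise. A degenerate point has \emph{finite order} $\lambda$ if there is a model $P$, which we then fix, such that $\lambda(P)=\lambda\in[2,\infty)$ and all blow-ups of $w-P$ have mean zero. It has \emph{infinite order} if $\sup_P\lambda(P)=\infty$.
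\end{defn}

\begin{lemma}\label{L:order}
Every degenerate point has finite or infinite order. If $x$ has infinite order, then
\begin{equation}\label{flat}
\dist(\xi,\Gamma^-)+|\nabla u^+(\xi)|^2-q_+^2\le C|\xi-x|^{n+4}\quad\text{for $\xi\in\Gamma^+$ near $x$.}
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $2\le\lambda=\lambda(P_\varphi)<\infty$. By \eqref{mean}, the even extension of $\M\wt w$ solves $\Delta\M\wt w=-\dv E'$, with $\|E'\|_r\le Cr^{\lambda+\eta-1}$. Choose $\lambda'\in(\lambda,\lambda+\eta)$ so that $(\lambda,\lambda']$ contains no integer. The usual comparison with harmonic functions on dyadic balls gives an even harmonic polynomial $h$ of degree less than $\lambda'$ such that
\[
\|\M\wt w-h\|_r\le Cr^{\lambda'} .
\]
Since $\|\M\wt w\|_r\le Cr^\lambda$, either $h=0$, or $\lambda$ is an integer and $h$ is homogeneous of degree $\lambda$. If $h=0$, the point has order $\lambda$. Otherwise we replace $\varphi$ with $\varphi'=\varphi+(m_+m_-)^{-1/2}h(\cdot,0)$. By \eqref{models},
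\[
\|w-P_{\varphi'}\|_r\le Cr^\lambda,\qquad\|\M(w-P_{\varphi'})\|_r\le Cr^{\lambda'}.
\]
So either the point has order $\lambda$, or $\lambda(P_{\varphi'})>\lambda$. Starting from $\varphi=0$, this process stops, or reaches $\lambda=\infty$, or produces an increasing sequence of integers. This proves the first assertion.

If the order is infinite, take $\lambda(P)$ very large. Interpolation between Lemma \ref{L:freq}(a) and the $C^{1,\eta}$ bound gives $|\wt w|+|\nabla\wt w|\le C|y|^{n+4}$. On $\{y_n=0\}$ we have $\G w=\G\wt w$ and $\pi_w\le C|\nabla\wt w|$, and \eqref{flat} follows.
\end{proof}

\begin{lemma}\label{L:closed}
For each compact set $K\subset\Omega$, the set of $g\in X$ for which some minimizer has a degenerate point in $K$ is closed.
\end{lemma}

\begin{proof}
Let $u_j\to u$, with degenerate points $x_j\to x$. By Theorem \ref{T:DSV}(c), $x$ is critical. We can normalize at $x$ and at $x_j$, for large $j$, with the same radius and so that the hodographs $w_j$ converge to $w$. By Lemma \ref{L:freq}(a), $\|w_j\|_r\le Cr^2$ uniformly. The same bound holds for $w$, so $\lambda(0)\ne3/2$.
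\end{proof}

\section{The free boundary near nondegenerate points}\label{S:regular}

\begin{theorem}\label{T:regular}
A nondegenerate critical point is a branch point, and near it properties (i)--(iii) of Theorem \ref{T:main} hold with $\gamma=\eta/2$.
\end{theorem}

\begin{proof}
Let $x_0$ be the point. All critical points $x$ near $x_0$ can be normalized with the same radius. Let $w$ be the normalized hodograph at one of them, and set $d=\G w$ and $d_r=r^{-3/2}d(r\,\cdot)$. By Lemma \ref{L:freq}(a), the $d_r$ are bounded in $H^1(B_1^+)$, uniformly in $x$.

If $\zeta=d$ on $\p B_r$ and $\zeta\ge0$ on $B_r'$, then \eqref{gap} gives $\int_{B_r^+}(\nabla d+E)\cdot\nabla(\zeta-d)\ge0$. Hence
\begin{equation}\label{am}
\int_{B_r^+}|\nabla d|^2\le\int_{B_r^+}|\nabla\zeta|^2+\int_{B_r^+}|E|^2\le\int_{B_r^+}|\nabla\zeta|^2+Cr^{n+1+2\eta}.
\end{equation}
Thus $d$ is an additive almost-minimizer, in the sense of \cite{DEST1}, on balls centered at $0$. Let $\zeta_r$ be the $3/2$-homogeneous extension of $d_r|_{S_1}$. Weiss' identity reads
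\[
\frac{d}{dr}W(d_r)=\frac{n+1}{r}\big(W(\zeta_r)-W(d_r)\big)+r\int_{S_1}|\p_rd_r|^2 .
\]
By \eqref{am} and (S5), $\frac d{dr}W(d_r)\ge\frac1{2r}W(d_r)-Cr^{2\eta-1}$. Since $\eta<1/4$, this gives $W(d_r)\le Cr^{2\eta}$. Using $\zeta_r$ itself as a competitor, we also get
\[
\frac d{dr}W(d_r)\ge r\int_{S_1}|\p_rd_r|^2-Cr^{2\eta-1}.
\]
By Lemma \ref{L:freq}, the limits of $d_r$ are $3/2$-homogeneous Signorini solutions, possibly zero, so $W(d_r)\to0$. Therefore $\int_0^r\rho\int_{S_1}|\p_\rho d_\rho|^2\,d\rho\le Cr^{2\eta}$. Summing over dyadic intervals, we find a unique limit $d_0$, with $\|d_r-d_0\|_1\le Cr^\eta$. Interpolation with the $H^1$ bound gives $\|d_r-d_0\|_{L^2(B_1')}\le Cr^{\eta/2}$.

By (S2), $d_0(y',0)=(b\cdot y')_+^{3/2}$ for some $b$. On $B_r'$, the distance from $\Gamma^+$ to $\Gamma^-$ is $(1+O(r^\eta))d$. So \eqref{sep} holds at every critical point $x$ near $x_0$, with a uniform constant and a bounded vector $b(x)\perp\nu(x)$. At $x_0$ the blow-ups of $w$ have degree $3/2$, hence mean zero. Thus $\|d\|_r=r^{3/2+o(1)}$, which shows that $b(x_0)\ne0$.

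Let $x,x'$ be critical points near $x_0$, let $r=|x-x'|$, and assume that $|b(x)|\ge|b(x_0)|/2$. We compare the two expansions \eqref{sep} on the part of $\Gamma^+\cap B(x,r)$ where $b(x)\cdot(\xi-x)\ge|b(x)|r/2$. There the affine functions $b(x)\cdot(\xi-x)$ and $b(x')\cdot(\xi-x')$ differ by at most $Cr^{1+\gamma}$ in quadratic mean. Since $\Gamma^+$ is $C^{1,\eta}$, it follows that
\begin{equation}\label{whit}
|b(x)-b(x')|\le C|x-x'|^\gamma,\qquad|b(x)\cdot(x-x')|\le C|x-x'|^{1+\gamma}.
\end{equation}
The case $x=x_0$ shows that the assumption on $b(x)$ holds near $x_0$.

Now normalize at $x_0$, with $b(x_0)$ a positive multiple of $e_{n-1}$, and identify $\Gamma^+$ with its projection on $\R^{n-1}$. The complement of the critical set is the disjoint union of the open sets $\{\G w>0\}$ and $\{\pi_w>0\}$. For small $\rho$, \eqref{whit} shows that the discs of radius $\rho/2$ centered at $\pm\rho e_{n-1}$ contain no critical point. Each of them thus lies in one of the two open sets. The first disc lies in $\{\G w>0\}$ by \eqref{sep}. The second lies in $\{\pi_w>0\}$, because by \eqref{gap} the functions $\rho^{-1/2}\pi_w(\rho\,\cdot)$ converge weakly to $-\p_nd_0$, which is positive on $\{y_{n-1}<0\}$.

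Consequently each segment parallel to $e_{n-1}$ that joins the two discs contains a critical point. By \eqref{whit} it contains only one, and these points form a $C^{1,\gamma}$ graph with normal $b$. We have $\G w>0$ above this graph and $\pi_w>0$ below it. The theorem follows.
\end{proof}

\begin{remark}\label{R:persist}
By Theorem \ref{T:DSV}(b), the inequalities $\G w>0$ and $\pi_w>0$ at the centers of the two discs persist for all minimizers close to $u$. These minimizers have a branch point on the segment between the centers.
\end{remark}

\section{Estimates for the difference of two solutions}\label{S:diff}

We now show that if two solutions differ in a suitable way at one scale, their difference cannot decay too fast at smaller scales. We start with compactness.

\begin{lemma}\label{L:compact}
Let $v_j$ be solutions with sources $f_j$, and let $w_j$ be solutions, in $B^+_{Rr_j}$. Assume that $\omega_j=\sup(|\nabla v_j|+|\nabla w_j|)\to0$. Let $s_j>0$, set $z_j=(v_j-w_j)(r_j\cdot)/s_j$, and assume that $r_j^2f_j(r_j\cdot)/s_j\to f$ uniformly. Suppose that $\|\G z_j\|_R$ is bounded and $\omega_j\inf_c\|\M z_j-c\|_R\to0$. Then, along a subsequence, the following hold.
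\begin{enumerate}[(a)]
\item $\G z_j\to d$ weakly in $H^1_\loc(B_R^+)$, with $-\Delta d=\G f$ for $y_n>0$. After even reflection, $-\Delta d^\pm\le(\G f)^\pm$ in $B_R$.
\item If $f=0$ and $|\G(v_j-w_j)|+r_j|\pi_{v_j}-\pi_{w_j}|=o(s_j)$ uniformly on $B'_{Rr_j}$, then $d=0$.
\item If $\|\M z_j\|_R$ is bounded, then $\M z_j$ converges weakly in $H^1_\loc(B_R^+)$ to a solution $h$ of $-\Delta h=\M f$ with $\p_nh=0$ on $B_R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{cacc}, the rescaled errors $E$ and $E'$ tend to zero in $L^2_\loc$. Testing \eqref{gap} with $\chi^2\G z_j$ and using \eqref{sign}, we see that $\G z_j$ is bounded in $H^1_\loc$. Now test with $\chi\beta(\G z_j)$, where $\chi\ge0$ and $\beta$ is bounded, Lipschitz and nondecreasing, with $\beta(0)=0$. We discard the boundary term and the term containing $\beta'$, which have good signs, and obtain
\[
\int\beta(d)\nabla d\cdot\nabla\chi\le\int\chi\,\beta(d)\,\G f .
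\]
Letting $\beta$ tend to $\pm\chi_{\{\pm t>0\}}$ gives the inequalities in (a). The equations in (a) and (c) are the limits of \eqref{gap} and \eqref{mean}. In case (b), $d$ is harmonic with zero Cauchy data on $B_R'$.
\end{proof}

\subsection{Points of finite order}
Let $Q$ be a nonzero homogeneous Signorini solution, and let $\Lambda$ be the interior of $\{Q(\cdot,0)=0\}$ in $\R^{n-1}$. A pair $z\in H^1_\loc$ is a \emph{$Q$-field with source $f$} if $\G z=0$ on $\Lambda$ and
\[
\int\nabla z\cdot\nabla\zeta=\int f\cdot\zeta
\]
for all compactly supported $\zeta\in H^1$ with $\G\zeta=0$ on $\Lambda$.

The Laplacian on the upper half-sphere, with Dirichlet conditions on $\Lambda$ and natural conditions elsewhere, has eigenvalues $\beta_i(\beta_i+n-2)$, where $0\le\beta_1\le\beta_2\le\dots$. By separation of variables, a $Q$-field without source in a half-ball is a sum of homogeneous $Q$-fields that are orthogonal on each half-sphere. The degrees are the $\beta_i$ for the gap, and integers for the mean.

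Given $\lambda\in[2,\infty)$, we set
\begin{equation}\label{k}
k=1\ \text{ if }\lambda=2,\qquad k=2\ \text{ if }\lambda>2 .
\end{equation}
The next lemma provides the $n$ modes mentioned in the introduction, and a spectral gap above them that does not depend on $Q$.

\begin{lemma}\label{L:spec}
There is a rational $\mu_0$, with $k<\mu_0<\min(\lambda,k+1)$, such that for every nonzero Signorini solution $Q$ that is homogeneous of degree $\lambda$, we have $\beta_n\le k$ and no $\beta_i$ lies in $(k,\mu_0]$.
\end{lemma}

\begin{proof}
With Neumann conditions on the whole equator, the degrees are integers and begin with $0$ once and $1$ repeated $n-1$ times. With Dirichlet conditions they begin with $1$ once and $2$ repeated $n-1$ times. If $\lambda$ is an even integer, then $\Lambda=\emptyset$ by (S3), and we are done.

Otherwise $k=2$, and $\beta_n\le2$ by comparison with the Dirichlet case. Also $\p_nQ\not\equiv0$ on $\{y_n=0\}$, since otherwise $Q(\cdot,0)$ would be a nonzero nonnegative polynomial of degree $\lambda$. By (S1), the solutions of degree $\lambda$ with $\|Q\|_1=1$ form a compact set in $C^1$. So $\Lambda$ contains a cap of the equator whose radius does not depend on $Q$.

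It remains to see that $\beta_{n+1}>2$ for the Dirichlet condition on such a cap. If not, some nonzero combination of the first $n+1$ eigenfunctions is orthogonal to $1,y_1,\dots,y_{n-1}$ and has Rayleigh quotient at most $2n$. It is then a spherical harmonic of degree $2$, even in $y_n$, which vanishes on the cap. This is impossible.
\end{proof}

For the rest of this subsection $w$ is the normalized hodograph at a point of finite order $\lambda$, with model $P$, and $\wt w=w-P$.

\begin{lemma}\label{L:limit}
In Lemma \ref{L:compact}, suppose that $w_j=w$, that $r_j\to0$, that $\|z_j\|_R$ is bounded, and that $s_j=o(\|\wt w\|_{2r_j})$. Suppose that $\wt w$ has a blow-up along $r_j$, with gap $Q$. Then the limit $z$ of $z_j$ is a $Q$-field with source $f$.
\end{lemma}

\begin{proof}
Set $t_j=\|\wt w\|_{2r_j}$ and $\pi_j=r_j\pi_w(r_j\cdot)/t_j$. By \eqref{cacc},
\[
\int_{B_R'}\chi^2\pi_j|\G z_j|\le Cs_j/t_j\to0 .
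\]
We rewrite the left side using \eqref{gap} for $\wt w$, with test function $\chi^2|\G z_j|$. The test functions converge weakly in $H^1$, and the rescalings of $\wt w$ converge strongly. Hence $\int_{B_R'}\chi^2|\p_nQ||\G z|=0$. On $\Lambda$, the function $\p_nQ$ is analytic and does not vanish on any open set, since $Q\not\equiv0$. Thus $\G z=0$ on $\Lambda$.

Both $(w-P)(r_j\cdot)/t_j$ and $(v_j-P)(r_j\cdot)/t_j$ converge in $L^2_\loc$ to $(Q/m_+,Q/m_-)$. Since $\pi_P=0$, \eqref{lin} shows that each of their components is a supersolution of a uniformly elliptic Neumann problem, with a source that tends to zero. Near a point where $Q>0$, we apply the local maximum principle to the positive part of $c$ minus the component, for a small $c>0$. It shows that the components are positive there for large $j$. So both pressures eventually vanish on each compact subset of $B_R'\cap\{Q>0\}$.

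We can now pass to the limit in \eqref{gap} for test functions that vanish near $\ol\Lambda$ and near the boundary of $\{Q(\cdot,0)=0\}$. By (S4), these are dense among the test functions with zero trace on $\Lambda$. The equation for the mean is Lemma \ref{L:compact}(c).
\end{proof}

Let $v$ be the normalized hodograph at another point of finite order $\lambda'$, with model $P'$. We say that $v$ is \emph{$\delta$-homogeneous at scale $r$} if $P'$ is defined and $|\nabla P'|\le\delta$ on $B^+_{2r}$, and $(v-P')(r\,\cdot)/\|v-P'\|_{2r}$ is within $\delta$, in the norm $\|\cdot\|_2$, of a pair whose mean is zero and whose gap is a Signorini solution, homogeneous of degree $\lambda'$. By Lemma \ref{L:freq}, for each $\delta$ this holds at all small scales.

\begin{lemma}\label{L:three}
Let $k<\mu<\mu_0$. There is $\delta=\delta(w,\mu)>0$ with the following property. If $r\le\delta$, $|\lambda'-\lambda|\le\delta$, and $v$ is $\delta$-homogeneous at scale $r$, then
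\[
\|v-w\|_{2r}\le2^\mu\|v-w\|_r\quad\text{implies}\quad\|v-w\|_r\le2^\mu\|v-w\|_{r/2}.
\]
\end{lemma}

\begin{proof}
Suppose that this fails for $v_j$, $P_j$ and $r_j$, with $\delta_j\to0$. Set $s_j=\|v_j-w\|_{r_j}>0$. By Lemma \ref{L:compact}, a subsequence of $z_j=(v_j-w)(r_j\cdot)/s_j$ has a limit $z$ in $B_2^+$, with
\begin{equation}\label{three}
\|z\|_2\le2^\mu,\qquad\|z\|_1=1,\qquad\|z\|_{1/2}\le2^{-\mu}.
\end{equation}
We claim that $\|z\|_\rho^2=\sum_ic_i\rho^{2\alpha_i}$, with $c_i\ge0$ and all $\alpha_i\ne\mu$. This contradicts \eqref{three}, which gives $\sum c_i(4^{\alpha_i-\mu}+4^{\mu-\alpha_i})\le2\sum c_i$. We may assume that $\wt w$ has a blow-up along $r_j$, with gap $Q$, and that we are in one of two cases.

\smallskip
\textbf{Case 1:} $s_j=o(\|\wt w\|_{2r_j})$. Then $z$ is a $Q$-field by Lemma \ref{L:limit}, and the claim follows from Lemma \ref{L:spec}.

\smallskip
\textbf{Case 2:} $\|\wt w\|_{2r_j}\le Cs_j$. Write
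\begin{equation}\label{split}
v_j-w=(P_j-P)+(v_j-P_j)-\wt w,
\end{equation}
and let $\sigma_j=\max(s_j,\|v_j-P_j\|_{2r_j})$. Then $\|P_j-P\|_{2r_j}\le C\sigma_j$. We rescale \eqref{split}, divide by $\sigma_j$, and take limits. By Lemma \ref{L:compact}(b) and (c), the first term on the right tends to a pair with zero gap and with an even harmonic mean. The other two terms tend to pairs with zero mean that are homogeneous of degree $\lambda$. If $\sigma_j/s_j\to\infty$ along a subsequence, then $v_j-P_j$ is the only term of \eqref{split} whose limit has a nonzero gap, which is absurd. So $\sigma_j\le Cs_j$. Thus $\M z$ is an even harmonic function and $\G z$ is homogeneous of degree $\lambda$. The claim follows.
\end{proof}

\subsection{Points of infinite order}
At these points we know nothing about the contact set. We use instead that the gap of a difference almost satisfies a maximum principle; compare with \cite{ACS}.

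Fix $C_0=C_0(n)$ with the following property: if $d$ is harmonic in the interior of $B_2^+$, $d\ge-d(e_n/2)$, and the even extension of $|d|$ is subharmonic, then
\begin{equation}\label{C0}
\|d\|_1\le\tfrac12C_0\,d(e_n/2).
\end{equation}
Such a constant exists because a nonnegative harmonic function is controlled in $L^1(B^+_{3/2})$ by its value at $e_n/2$, and $|d|$ satisfies the mean value inequality.

For a pair $z$, let $A(r)$ be the average of $\G z$ on $B(re_n/2,r/4)$. We say that $z$ is \emph{positive at scale $r$} if $A(r)>0$ and
\begin{equation}\label{pos}
\|(\G z)^-\|_r\le\ep_1A(r),\qquad\|\G z\|_r\le C_0A(r),\qquad\inf_c\|\M z-c\|_r\le r^{-\eta/2}A(r),
\end{equation}
where $\ep_1$ is given by the next lemma.

\begin{lemma}\label{L:pos}
There are $\theta,\ep_1,r_*\in(0,1/8)$ and $C$, depending only on $n$ and $q_\pm$, with the following property. Let $r\le r_*$, and let $v,w$ be solutions in $B_r^+$ with $|\nabla v|+|\nabla w|\le3r^\eta$. If $z=v-w$ is positive at scale $r$, then it is positive at scale $\theta r$, and
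\begin{equation}\label{posconc}
A(\theta r)\ge\theta^2A(r),\qquad A(r)\le C\sup_{B_r'}\big(|\G z|+r|\pi_v-\pi_w|\big).
\end{equation}
\end{lemma}

\begin{proof}
Consider any sequence of such pairs with $r_j\to0$. Lemma \ref{L:compact} applies with $R=1$ and $s_j=A(r_j)$. The limit $d$ is harmonic for $y_n>0$, the functions $d^\pm$ are subharmonic in $B_1$, $d(e_n/2)=1$, and $\|d^-\|_1\le\ep_1$. Since $d\ne0$, Lemma \ref{L:compact}(b) gives the second inequality in \eqref{posconc} for small $r$.

By subharmonicity, $d\ge-C\ep_1$ in $B_{7/8}$. Harnack's inequality and Hopf's lemma, applied to $d+C\ep_1$, give
\[
d\ge4c\,y_n-C\ep_1\quad\text{in }B^+_{3/4},
\]
with $c=c(n)>0$. Thus, in $B_{3/4}$, the function $d^-$ is at most $C\ep_1$ and is supported in $\{|y_n|\le C\ep_1\}$. By subharmonicity again, $d^-\le C\ep_1^2$ in $B_{1/2}$. If $\ep_1$ is small enough, depending on $\theta$, we conclude that $d(\theta e_n/2)>c\theta$ and $\|d^-\|_\theta\le\frac12\ep_1d(\theta e_n/2)$. Also \eqref{C0} applies to $d(\theta\,\cdot)$. Hence, for small $r$, we have $A(\theta r)\ge c\theta A(r)$, and the first two conditions in \eqref{pos} hold at scale $\theta r$.

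For the third condition, \eqref{cacc} gives $r\|E'\|_{r/2}\le Cr^{\eta/2}A(r)$. Comparing the even extension of $\M z$ with its harmonic replacement in $B_{r/2}$, we get for small $r$
\[
\inf_{c'}\|\M z-c'\|_{\theta r}\le\big(C\theta r^{-\eta/2}+C_\theta r^{\eta/2}\big)A(r)\le C_1r^{-\eta/2}A(\theta r),
\]
where $C_1$ does not depend on $\theta$. We choose first $\theta\le c$ so that $C_1\le\theta^{-\eta/2}$, then $\ep_1$, and then $r_*$.
\end{proof}

\section{Prescribing the difference from the boundary}\label{S:runge}

For $g\in X$, let $\mathfrak m(g)$ be the largest value of $\int_\Omega u$ among the minimizers with data $g$. The function $\mathfrak m$ is upper semicontinuous, and $t\mapsto\mathfrak m(g+t)$ is nondecreasing by Lemma \ref{L:comp}.

\begin{defn}
We say that $g$ is \emph{stable} if $t\mapsto\mathfrak m(g+t)$ is differentiable at $t=0$.
\end{defn}

The stable data form a Borel set, and $g+t$ is stable for every $g$ and almost every $t$.

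In this section $g$ is stable, and $u_t$ is a minimizer that attains $\mathfrak m(g+t)$. By Lemma \ref{L:comp}, a minimizer whose data are at distance less than $t$ from $g$ lies between $u_{-t}$ and $u_t$. It follows that $u=u_0$ is the only minimizer with data $g$, and that minimizers converge uniformly to $u$ when their data converge uniformly to $g$.

We normalize $u$ at a critical point, rescale $\Omega$ and the data accordingly, and write $w_t$ for the hodograph of $u_t$, with $w=w_0$. For $t'<t$ we have $u_{t'}\le u_t$, and so
\begin{equation}\label{stable}
\sup_{B_7^+}|w_t-w_{t'}|\le C\int_\Omega(u_t-u_{t'})\le C(t-t')+o(|t|+|t'|)
\end{equation}
by Lemma \ref{L:moser}(a). In particular, if $v$ is the hodograph of a minimizer with data $g'$ close to $g$, then
\begin{equation}\label{lip}
\sup_{B_7^+}|v-w|\le C\|g'-g\|_\infty .
\end{equation}

Let $U^\pm$ be the component of $\{x\in\ol\Omega:\pm u>0\}$ that contains $\pm e_n$. It meets $\p\Omega$ by the maximum principle. The set $U^\pm\sm\ol B_2$ is connected, because $\Gamma^\pm$ are flat graphs in $B_{10}$. Fix bounded connected open sets $T^\pm\subset\R^n$ such that $T^\pm$ contains $\pm e_n/2$ and a point outside $\ol\Omega$, and $\ol{T^\pm}\cap\ol\Omega\subset U^\pm$. Set $T=T^+\cup T^-$.

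The next estimate is the only place where the free boundary far from the origin matters.

\begin{lemma}\label{L:global}
Let $u^j$ be minimizers whose data tend uniformly to $g$. Let $\psi_j\in C_c^\infty(T\cup B_1)$ tend to zero in $C^2$, with $|\psi_j|<|u^j|$ on $\ol\Omega\cap\operatorname{supp}\psi_j$. Let $\hat v_j$ be the hodograph of $\hat u^j=u^j+\psi_j$. Suppose that $\delta_j\to0$ and
\[
\|\hat u^j-g\|_{L^\infty(\p\Omega)}+\|\Delta\psi_j\|_{L^\infty(\Omega\sm B_{1/2})}+\|\Delta\psi_j\|_{L^{2n/(n+2)}(\Omega)}<\delta_j .
\]
Then $\|\hat v_j-w\|_{H^1(B_4^+)}=O(\delta_j)$.
\end{lemma}

\begin{proof}
Set
\[
t_j=\inf\{t>0:\hat u^j\le u_t\text{ on }\ol\Omega\sm B_2\}.
\]
For fixed small $t$ and large $j$ we have $u^j\le u_{t/2}$, and $u_t-u_{t/2}$ is positive on $\ol T\cap\ol\Omega$ by the strong maximum principle. Hence $t_j\to0$. We claim that $t_j=O(\delta_j)$.

Suppose instead that $t_j/\delta_j\to\infty$ along a subsequence, and set $t^\pm=(1\pm\ep)t_j$ with $0<\ep<1/2$. Below, the constants do not depend on $\ep$ or $j$, and $j$ is large. The function $u_{t^+}-\hat u^j$ is nonnegative outside $B_2$ and is at least $t_j/2$ on $\p\Omega$. Its Laplacian is bounded by $\delta_j$ on any fixed compact subset of $U^\pm\sm\ol B_2$. A barrier at $\p\Omega$ and Harnack's inequality give
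\begin{equation}\label{tube}
u_{t^+}-\hat u^j\ge ct_j\quad\text{on }(\ol T\cap\ol\Omega\sm B_3)\cup B(4e_n,1)\cup B(-4e_n,1).
\end{equation}

Let $z=\hat v_j-w_{t^+}$ and $Z=(z_+,-z_-)$. Then $Z_\pm\ge0$ in $B_9^+\sm B_3$. We test the equation with the negative parts of $Z_\pm$, as in Lemma \ref{L:moser}. By \eqref{hod} and Sobolev's inequality, these negative parts are $O(\delta_j)$ in $L^{2^*}$. By Lemma \ref{L:moser}(a), $Z_\pm\ge-C\delta_j$ in $B_8^+\sm B_1$. By \eqref{tube}, $Z_\pm\ge ct_j$ on $B(4e_n,1/2)$. Lemma \ref{L:moser}(b) now gives
\begin{equation}\label{annulus}
Z_\pm\ge ct_j\quad\text{on }B_6^+\sm B_{3/2}.
\end{equation}

By \eqref{stable}, $|w_{t^+}-w_{t^-}|\le C\ep t_j+o(t_j)$ on $B_7^+$. The same bound holds for $u_{t^+}-u_{t^-}$ on $\ol T\cap\ol\Omega$, since this function is harmonic nearby and equals $2\ep t_j$ on $\p\Omega$. For small $\ep$, \eqref{tube} and \eqref{annulus} therefore imply that $\hat u^j\le u_{t^-}$ on $\ol T\cap\ol\Omega\sm B_3$ and on $B_5\sm B_2$. On the remaining set $\Omega\sm(\ol T\cup\ol B_4)$ we have $\hat u^j=u^j$, and $\hat u^j<u_{t^-}$ on $\p\Omega$. So a component of $\{u^j>u_{t^-}\}$ that met this set would be relatively compact in $\Omega$. By Lemma \ref{L:comp} there is none. Thus $\hat u^j\le u_{t^-}$ on $\ol\Omega\sm B_2$, against the definition of $t_j$. This proves the claim.

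The same argument from below gives $u_{-C\delta_j}\le\hat u^j\le u_{C\delta_j}$ outside $B_2$. By \eqref{stable}, $|\hat v_j-w|\le C\delta_j$ on $B_7^+\sm B_3$. We finish by applying \eqref{cacc}, with $\chi=1$ on $B_4$ and supported in $B_7$, together with Sobolev's inequality.
\end{proof}

Next we show that boundary data can imitate sources placed very near the critical point. Set $D=B(4e_n,1)$.

\begin{lemma}\label{L:source}
Let $\mathcal F$ be a finite-dimensional normed space of pairs in $C_c^\infty(D)$, and let $r_j\to0$. For large $j$ there are linear maps $h_j:\mathcal F\to C^\infty(\p\Omega)$ and numbers $\kappa_j>0$ with the following property. Let $f_j\to f$ in the unit sphere of $\mathcal F$, let $0<s_j\le\kappa_j$, and let $u^j$ be minimizers whose data $g_j$ satisfy
\begin{equation}\label{data}
\|g_j-g-s_jh_j(f_j)\|_\infty\le\kappa_js_j .
\end{equation}
Then the hodograph of $u^j$ agrees on $B^+_{2r_j}$ with a solution $\hat v_j$ in $B_4^+$, with source $\hat f_j$, such that $\hat v_j\to w$ in $C^1$ and $r_j^2\hat f_j(r_j\cdot)/s_j\to f$ locally uniformly. Moreover $z_j=(\hat v_j-w)(r_j\cdot)/s_j$ satisfies
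\begin{equation}\label{energy}
\|\nabla z_j\|_{L^2(B^+_{4/r_j})}+\|z_j\|_{L^{2^*}(B^+_{4/r_j})}=O(1).
\end{equation}
\end{lemma}

\begin{proof}
For $f\in\mathcal F$ and $\pm x_n>0$, set $\Phi_jf(x)=\pm q_\pm r_j^{-2}f_\pm(x'/r_j,\pm x_n/r_j)$. This function is supported in $T_j=T_j^+\cup T_j^-$, where
\[
T_j^\pm=T^\pm\cup\{x:\ 5r_j/2<|x|<1,\ \pm x_n>|x|/2\}.
\]
The sets $T_j^\pm$ are connected, and $\ol{T_j^\pm}\cap\ol\Omega\subset U^\pm$.

A measure on $\ol\Omega$ that annihilates $\Delta C_c^\infty(T_j)$ is a harmonic function in $T_j$. It vanishes on $T_j^\pm\sm\ol\Omega$, hence on $T_j$. By the Hahn--Banach theorem, $\Phi_jf$ is a uniform limit on $\ol\Omega$ of functions in $\Delta C_c^\infty(T_j)$. Applying this to a basis of $\mathcal F$, we find a linear map $\Psi_j:\mathcal F\to C_c^\infty(T_j)$ such that
\[
|\Delta\Psi_jf-\Phi_jf|\le r_j^n|f|\quad\text{on }\ol\Omega .
\]
We define $h_j(f)=-\Psi_jf|_{\p\Omega}$.

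We choose $\kappa_j\le r_j^n$ after $\Psi_j$, so small that Lemma \ref{L:global} applies with $\psi_j=s_j\Psi_jf_j$ and that $\|\hat v_j-w\|_{C^1}\le r_j^2$. This is possible by Theorem \ref{T:DSV}(b). The convergence of the sources follows from \eqref{hod}, and the two hodographs agree on $B^+_{2r_j}$ because $\psi_j=0$ in $B_{5r_j/2}$. Finally, $\Phi_jf_j$ is supported in $B_{5r_j}$ and has norm $O(r_j^{(n-2)/2})$ in $L^{2n/(n+2)}$. So we may take $\delta_j=Cs_jr_j^{(n-2)/2}$ in Lemma \ref{L:global}. Sobolev's inequality and a rescaling give \eqref{energy}.
\end{proof}

For $k=1,2$, let $N_k$ be the dimension of the space of polynomials of degree at most $k$ on $\R^{n-1}$. It is also the dimension of the space of harmonic polynomials of degree at most $k$ that are even in $y_n$. We call a finite-dimensional subspace of $X$ \emph{rational} if it is spanned by restrictions of polynomials with rational coefficients.

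\begin{lemma}\label{L:start}
Let $r_0>0$. In each of the two cases below there are $r\in(0,r_0)$, $\kappa>0$, and a rational subspace $V$, such that the stated conclusion holds for the hodograph $v$ of every minimizer whose data $g'$ satisfy
\begin{equation}\label{cone}
0<s:=\|g'-g\|_\infty\le\kappa,\qquad\dist(g'-g,V)\le\kappa s .
\end{equation}
\begin{enumerate}[(a)]
\item The origin has finite order, $k$ is given by \eqref{k}, and $\mu>k$. Then $\dim V=N_k+n$, and
\[
\|v-w\|_r\ge\kappa s,\qquad\|v-w\|_{2r}\le(2^\mu-\kappa)\|v-w\|_r .
\]
\item The origin is any critical point. Then $\dim V=1$, and one of $\pm(v-w)$ is positive at scale $r$, with $A(r)\ge\kappa s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $r_j\to0$ along which $\wt w$ has a blow-up, with gap $Q$. For a compactly supported pair $f\in L^2$, the Lax--Milgram theorem gives a unique $Q$-field $\mathcal Rf$ in $\R^n_+$ with source $f$, such that $\mathcal Rf\in L^{2^*}$ and $\nabla\mathcal Rf\in L^2$. The operator $\mathcal R$ is symmetric.

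Every homogeneous $Q$-field $Y$ without source is a limit in $L^2(B_2^+)$ of fields $\mathcal Rf$ with $f\in C_c^\infty(D)$. Indeed, suppose that $\zeta\in L^2(B_2^+)$ is orthogonal to all these fields. Then $\mathcal R\zeta=0$ on $D$, and hence on $\R^n_+\sm\ol B_2$ by analyticity. So $\mathcal R\zeta$ is a test pair for $Y$, and $\int\zeta\cdot Y=\int\nabla\mathcal R\zeta\cdot\nabla Y=0$.

By Lemma \ref{L:spec}, the homogeneous $Q$-fields of degree at most $k$ span a space of dimension at least $N_k+n$. Every $Y$ in this space satisfies $\|Y\|_2\le2^k\|Y\|_1$. Fix $k<\mu'<\mu$. Approximating $N_k+n$ independent fields, we find a space $\mathcal F$ of this dimension and $c>0$ such that
\begin{equation}\label{Rf}
\|\mathcal Rf\|_1>c,\qquad\|\mathcal Rf\|_2<2^{\mu'}\|\mathcal Rf\|_1\qquad\text{for }f\in\mathcal F,\ |f|=1 .
\end{equation}
Apply Lemma \ref{L:source}, and decrease $\kappa_j$ so that $\kappa_j=o(\|\wt w\|_{2r_j})$. For any sequence as in that lemma, \eqref{energy} and Lemma \ref{L:limit} show that $z_j\to\mathcal Rf$ in $L^2_\loc$. So there is a large $j$ such that, for all $f_j$, $s_j$ and $u^j$ as in \eqref{data}, the hodograph $v$ of $u^j$ satisfies
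\[
\|v-w\|_{r_j}\ge cs_j,\qquad\|v-w\|_{2r_j}\le2^{\mu'}\|v-w\|_{r_j}.
\]
The map $h_j$ is injective, since otherwise we could take $u^j=u$. Polynomials are dense in $C(\p\Omega)$, so there is an injective linear map within $\kappa_j/2$ of $h_j$ whose image $V$ is rational. For small $\kappa$, \eqref{cone} implies \eqref{data} with some $s_j$ comparable to $s$. This proves (a), with $r=r_j$.

(b) Take any $r_j\to0$ and $\mathcal F=\R f$, where $\G f\ge0$ and $\G f\not\equiv0$. Consider a sequence as in Lemma \ref{L:source} with $f_j=f$, and let $d$ be a limit of $\G z_j$. By Lemma \ref{L:compact} and \eqref{energy}, $d^-$ is subharmonic in $\R^n$ and belongs to $L^{2^*}$. So $d\ge0$. Since $-\Delta d=\G f$, we have $d>0$ for $y_n>0$. The source vanishes in $B_2^+$, so \eqref{C0} holds. Since $\M z_j$ is bounded in $L^2(B_1^+)$, the pair $\hat v_j-w$ is positive at scale $r_j$ for large $j$, and $A(r_j)/s_j$ stays away from zero. If $f_j=-f$, the same holds for $w-\hat v_j$. We conclude as in (a).
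\end{proof}

\section{Generic regularity of branch points}\label{S:generic}

\begin{theorem}\label{T:null}
The set of stable $g\in X$ whose minimizer has a degenerate point is contained in a countable union of closed sets $S$ with the following property: there is a rational subspace $V$ such that $S\cap(g_0+V)$ has Lebesgue measure zero in $g_0+V$ for every $g_0\in X$.
\end{theorem}

\begin{proof}
Let $\mathcal D$ be the set of pairs $(g,x)$ such that $g$ is stable and $x$ is a degenerate point of its minimizer. We attach to each pair a jet $\mathbf j$, which lies in one of three closed submanifolds $\mathcal J$ of Euclidean spaces, and an exponent $\vartheta$.
\begin{itemize}
\item If $x$ has order $2$, then $\mathbf j=(x,\nu(x))$.
\item If $x$ has finite order $\lambda>2$ and model $P_\varphi$, then $\mathbf j=(x,\nu(x),\Sigma)$. Here $\Sigma$ is $D^2\varphi(0)$, written in the original coordinates as a symmetric matrix with $\Sigma\nu(x)=0$.
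\item If $x$ has infinite order, then $\mathbf j=x$.
\end{itemize}
Let $m=\dim\mathcal J$. In the first two cases $m=N_k+n-1$, and we set $\vartheta=2m/(2m+1)$. In the third, $m=n$ and we set $\vartheta=n+1$. With $V$ given by part (a) of Lemma \ref{L:start} in the first two cases and by part (b) in the third,
\begin{equation}\label{count}
m<\vartheta\dim V .
\end{equation}
We will split $\mathcal D$ into countably many classes. In each class $\mathcal J$, $V$ and $\kappa$ are fixed, the jets are bounded, and any two pairs satisfy
\begin{equation}\label{holder}
\|g-g'\|_\infty\le|\mathbf j-\mathbf j'|^\vartheta+\kappa^{-1}\dist(g-g',V).
\end{equation}

This implies the theorem. Indeed, \eqref{holder} extends to the closure of the set of points $(g,\mathbf j)$ of a class in $X\times\mathcal J$. The projection $S$ of this closure on $X$ is closed, because the jets are bounded. By \eqref{holder}, $S\cap(g_0+V)$ is the image of a subset of $\mathcal J$ under a $\vartheta$-H\"older map. Its Hausdorff dimension is at most $m/\vartheta$, which is less than $\dim V$ by \eqref{count}.

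To define the classes, we first fix the type of jet, an integer bound for $|\mathbf j|$, and a rational radius of normalization. We then fix the further parameters listed below. It suffices to prove \eqref{holder} when $s=\|g-g'\|_\infty$ is less than a positive rational threshold that depends on $(g,x)$ and on these parameters. For we can then fix the threshold too, and cover $X$ by countably many sets of smaller diameter.

So suppose that $s$ is small and that \eqref{holder} fails. Then \eqref{cone} holds, and
\begin{equation}\label{close}
\ell:=|\mathbf j-\mathbf j'|<s^{1/\vartheta}.
\end{equation}
We normalize at $x$; this changes $s$ and $\ell$ only by bounded factors. Let $w$ and $v$ be the hodographs, in these coordinates, of the minimizers with data $g$ and $g'$.

\smallskip
\textbf{Case 1:} $x$ has finite order $\lambda$. Let $\mu_0$ be given by Lemma \ref{L:spec}, and choose a rational $\mu\in(k,\mu_0)$ such that
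\begin{equation}\label{mu}
\frac{2(\mu-k)}{\mu_0-\mu}<\frac1{2m}.
\end{equation}
Choose a rational $\delta$ as in Lemma \ref{L:three}, a rational $\bar\lambda$ within $\delta/2$ of $\lambda$, and a rational $r_0\le\delta$ such that $w$ is $\delta$-homogeneous at all scales below $r_0$. Let $P^{(k)}$ be the Taylor polynomial of degree $k$ of the model. Since $\mu_0<\min(\lambda,k+1)$, there is an integer $C_2$ such that
\begin{equation}\label{taylor}
\|w-P^{(k)}\|_\rho\le C_2\rho^{\mu_0}\quad\text{for }\rho\le1 .
\end{equation}
Take $r<r_0$, $V$ and a rational $\kappa$ from Lemma \ref{L:start}(a). The parameters fixed in a class are $\mu_0,\mu,\delta,\bar\lambda,r_0,C_2,V$ and $\kappa$.

The conditions involving $\delta$-homogeneity and \eqref{taylor} are invariant under rotations about the normal. We may therefore normalize at $x'$ in a frame that differs from the frame at $x$ by at most $C\ell$. The normalized hodograph $v'$ at $x'$ then satisfies $|v'-v|\le C\ell$ on $B_1^+$. Since $\vartheta<1$, \eqref{close} gives $\ell=o(s)$. So for small $s$, Lemma \ref{L:start}(a) yields
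\[
\|v'-w\|_r\ge cs,\qquad\|v'-w\|_{2r}\le2^\mu\|v'-w\|_r .
\]
Lemma \ref{L:three} applies at every scale $\rho=2^{-i}r$, $i\ge0$. By induction,
\[
\|v'-w\|_\rho\ge cs\rho^\mu .
\]
On the other hand, $P^{(1)}=0$, and by \eqref{models} $P^{(2)}$ is a linear function of $D^2\varphi(0)$. So \eqref{taylor}, applied at both points, gives $\|v'-w\|_\rho\le C\ell\rho^k+2C_2\rho^{\mu_0}$. By \eqref{close},
\[
c\le Cs^{1/(2m)}\rho^{k-\mu}+Cs^{-1}\rho^{\mu_0-\mu}.
\]
Take $\rho$ comparable to $s^{2/(\mu_0-\mu)}$. By \eqref{mu}, the right side tends to zero with $s$. This is a contradiction.

\smallskip
\textbf{Case 2:} $x$ has infinite order. Take $r<r_*$, $V$ and a rational $\kappa$ from Lemma \ref{L:start}(b). The parameters fixed in a class are $V$, $\kappa$, and an integer constant and a rational radius for which \eqref{flat} holds.

By \eqref{lip} and interpolation with the $C^{1,\eta}$ bounds, $|\nabla v-\nabla w|\le Cs^{\eta/(1+\eta)}$ on $B_1^+$. With \eqref{norm}, this gives $|\nabla v|+|\nabla w|\le3\rho^\eta$ on $B_\rho^+$ whenever $s^{1/2}\le\rho\le1$ and $s$ is small. We can thus iterate Lemma \ref{L:pos}, for $v-w$ or for $w-v$, from the scale $r$ down to a scale $\rho=\theta^ir$ comparable to $s^{1/(n+1)}$. We obtain
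\[
c\rho^{n+3}\le c's\rho^2\le A(\rho)\le C\sup_{B_\rho'}\big(\G v+\G w+\pi_v+\pi_w\big).
\]
By \eqref{close}, $|x-x'|\le C\rho$. So \eqref{flat}, applied at $x$ and at $x'$, bounds the right side by $C\rho^{n+4}$. This is a contradiction for small $s$, and \eqref{holder} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\mathcal G$ be the set of $g\in X$ for which the minimizer is unique and has no degenerate point. For $g\in\mathcal G$, Theorem \ref{T:regular} applies at every critical point. Near the other two-phase points, $\Gamma^+=\Gamma^-$ is a $C^{1,\eta}$ hypersurface on which $|\nabla u^\pm|>q_\pm$. This gives (i)--(iii).

For each $i\ge1$, the set of data that have two minimizers at uniform distance at least $1/i$ is closed. Together with Lemma \ref{L:closed}, this shows that $\mathcal G$ is a $G_\delta$ set.

Stable data have a unique minimizer. So $X\sm\mathcal G$ is covered by the sets $S$ of Theorem \ref{T:null} and by the Borel set of unstable data. The latter has the same property as the sets $S$, with $V$ the space of constants. Fix one of these sets, and choose $d$ so that its space $V$ lies in the space $V_d$ of restrictions of polynomials of degree at most $d$. By Fubini's theorem, the set meets every translate of $V_d$ in a null set. Conditionally on the $t_\alpha$ with $|\alpha|>d$, the random datum in \eqref{random} has an absolutely continuous law on a translate of $V_d$. It therefore avoids the set almost surely. This proves \eqref{random}. Letting $\ep\to0$ shows that $\mathcal G$ is dense.
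\end{proof}

\end{document}
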